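# Nearly Optimal Derandomization of Sparse JL and Polynomial Threshold Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bounded independence samples sparse, and sparse sign-consistent, Johnson–Lindenstrauss matrices on $\mathbb R^n$ with failure probability $\delta$ from $O(\log n\log(1/\delta))$ random bits. We show that $O(\log n+\log(1/\delta)\log\log(1/\delta))$ bits suffice for every distortion, with the same order of dimension and sparsity. This improves the bound of Kane, Meka, and Nelson even for dense matrices.

The result comes from a general theorem. For every constant $d$, we construct an explicit generator with this seed length that preserves every tail probability of every degree-$d$ polynomial of Rademachers up to an additive $\delta$. In other words, it fools polynomial threshold functions, and its seed length is optimal up to the factor $\log\log(1/\delta)$. To our knowledge, no seed length polylogarithmic in $n/\delta$ was known even for quadratic forms, and the bound is also new for halfspaces. The proof splits the high-order Fourier part of $e^{\mathrm if}$ into pieces whose squared moduli involve only polynomials of lower degree than $f$.

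## 1 Introduction

A Johnson–Lindenstrauss (JL) distribution is a distribution over $m\times n$ real matrices $A$ such that every unit vector $x\in\mathbb R^n$ satisfies
$$\mathbb P\big[1-\epsilon\le\|Ax\|_2\le1+\epsilon\big]>1-\delta.\tag{1}$$
Such distributions exist with $m=O(\epsilon^{-2}\log(1/\delta))$ [JL84]. Fast multiplication calls for small *sparsity* $s$, the maximum number of nonzero entries in a column. Models of neural compression also call for *sign-consistency*, meaning that no column has entries of both signs [AGMS14]. Both requirements can be met.

**Theorem 1** ([KN14; AGMS14; Jag19]). *For $0<\epsilon<1$ and $0<\delta<1/4$, condition (1) holds for*

* *(a) a distribution with $m=O(\epsilon^{-2}\log(1/\delta))$ and $s=O(\epsilon^{-1}\log(1/\delta))$;*
* *(b) a sign-consistent distribution with $m=O(B\epsilon^{-2}\log_B^2(1/\delta))$ and $s=O(\epsilon^{-1}\log_B(1/\delta))$, for any $e\le B\le1/\delta$.*

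### JL with randomness constraints

The number of random bits that describe $A$ is called its *seed length*. A streaming algorithm must store the seed, and a derandomization by enumeration must try every seed. Nonconstructively, $O(\log(n/\delta))$ bits suffice. The standard implementations of Theorem 1 use $O(\log n\log(1/\delta))$ bits. For dense matrices, a better explicit bound is known.

**Theorem 2** ([KMN11]). *There is an explicit distribution satisfying (1) with $m=O(\epsilon^{-2}\log(1/\delta))$ and seed length $O(\log n+\log(1/\delta)\log(\log(1/\delta)/\epsilon))$.*

When $\epsilon$ and $\delta$ are inverse polynomials in $n$, both explicit bounds are of order $\log^2n$. Throughout, let $0<\delta<1/4$ and put
$$L(n,\delta)=\log n+\log(1/\delta)\log\log(1/\delta).$$

**Theorem 3.** *Both parts of Theorem 1 hold for explicit distributions with seed length $O(L(n,\delta))$.*

The error $\|Ax\|_2^2-1$ is a low-degree function of the random choices behind $A$. Much work has gone into the moments and tails of such functions, including the Rademacher bound of [Jag19] and the recent two-sided estimates of [Mel26]. This suggests a broader question: how many random bits does it take to reproduce the *distribution* of every low-degree polynomial? Our main result answers it up to a doubly logarithmic factor.

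**Theorem 4.** *For every $d\ge1$ there is an explicit generator with seed length $O_d(L(n,\delta))$ whose output $G\in\{\pm1\}^n$ has the following property. For every real polynomial $f$ of degree at most $d$ and every $\theta\in\mathbb R$,*
$$\big|\,\mathbb P[f(G)\ge\theta]-\mathbb P[f(U)\ge\theta]\,\big|\le\delta,$$
*where $U$ is uniform on $\{\pm1\}^n$.*

Such a generator is said to fool degree-$d$ *polynomial threshold functions*. For $\delta\ge2^{-n}$ it needs $\Omega(\log n+\log(1/\delta))$ bits, because its support must span $\mathbb R^n$ and every single point is cut off by a halfspace. The best earlier bounds that we know of are the following.

| Degree | Seed length | Reference |
|---|---|---|
| $1$ | $O(\log n+\log^2(1/\delta))$ | [MZ13] |
| $1$ | $O(\log(n/\delta)(\log\log(n/\delta))^2)$ | [GKM18] |
| $2$ | $\log n\cdot\exp(\tilde O(\sqrt{\log(1/\delta)}))$ | [KR18] |
| $d$ | $O_d(\log n\cdot\mathrm{poly}(1/\delta))$ | [MZ13; Kan17] |
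| $d$ | $2^{O(\sqrt{d\log n})}+\mathrm{polylog}(1/\delta)$ | [ST18] |

For fixed $d\ge2$ and $\delta=1/\mathrm{poly}(n)$, Theorem 4 lowers the seed length from $2^{O(\sqrt{\log n})}$ to $O(\log n\log\log n)$.

We also obtain seed length $O_d(\log(n/\delta)\log\log(n/\delta))$ for polynomials of arbitrary independent real variables (Section 5.2). For gaussians, earlier work gave a polylogarithmic dependence on $1/\delta$ in degree two [Kan15] and a subpolynomial one in higher degree [Kan14].

Both of our theorems follow from a statement about characteristic functions. Let $\Sigma=\{0,1\}^w$. A function $f:\Sigma^n\to\mathbb R$ has *degree $d$* if it is a sum of functions that each depend on at most $d$ coordinates. We then call $e^{\mathrm if}$ a *phase of degree $d$*. A random vector $G$ *$\delta$-fools* $F$ if $|\mathbb EF(G)-\mathbb EF(U)|\le\delta$ for uniform $U$.

**Theorem 5.** *There is an explicit generator with seed length $O_d(w+L(n,\delta))$ that $\delta$-fools every phase of degree $d$ on $\Sigma^n$.*

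Theorem 4 is optimal up to a constant depending on $d$ whenever $\log(1/\delta)\le\log n/\log\log n$. For smaller $\delta$ we do not remove the factor $\log\log(1/\delta)$, so an explicit JL distribution of optimal dimension with seed length $O(\log(n/\delta))$ remains open in that range. We do not optimize the dependence on $d$.

### Proof Techniques

Following Gopalan, Kane, and Meka [GKM18], we work with characteristic functions and repeatedly shrink the number of variables and the alphabet. The amount of independence grows as the number of variables falls, as in [KMN11; CRSW13]. One step replaces the variable $x_i$ by $z_i+c_iy_{H(i)}$, where $z,c,H$ have bounded independence and $y$ is a shorter vector.

To analyze a step, we group Fourier characters by the position of their $k$th nonzero coordinate. This decomposition is due to Forbes and Kelley [FK18], who used it for branching programs in the "bounded independence plus noise" framework of [HLV18]. We add two ingredients.

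First, the squared modulus of each group is a combination of phases of lower degree, which allows an induction on $d$. Lowering the degree by squaring is familiar from polynomials over $\mathbb F_2$ [Vio09; CHHL19]. Here it is applied to a Fourier remainder and needs no algebraic structure on $f$.

Second, we order the coordinates by a hash function whose buckets grow geometrically. The first $k$ coordinates of any fixed character are then unlikely to crowd into one bucket. As a result, one short random symbol per bucket can play the role of independent noise on every coordinate.

### 1.1 Notation

Logarithms are in base two, and $U$ is uniform on the relevant domain. We write $\|X\|_p=(\mathbb E|X|^p)^{1/p}$, and $\lesssim$ and $\simeq$ hide universal constants. A generator is *explicit* if, for fixed $d$, any output coordinate can be computed in time polynomial in the seed length. Random low-degree polynomials give $n$ uniform, $q$-wise independent $b$-bit strings from $O(q(b+\log n))$ bits. The necessary finite fields can be constructed deterministically [Sho90].

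We identify $\Sigma$ with the field $\mathbb F_{2^w}$. The characters of $\Sigma^n$ are $\chi_\alpha(x)=(-1)^{\mathrm{Tr}(\sum_i\alpha_ix_i)}$ for $\alpha\in\Sigma^n$, and $|\alpha|$ is the number of nonzero coordinates of $\alpha$. Characters are phases of degree one. A phase $F=\sum_\alpha\hat F(\alpha)\chi_\alpha$ satisfies $\sum_\alpha|\hat F(\alpha)|^2=1$.

For a random vector $X\in\Sigma^n$, define
$$\operatorname{err}(F,X)=\max_{\xi\in\Sigma^n}|\mathbb EF(\xi+X)-\mathbb EF(U)|.$$
This is a seminorm in $F$. It does not increase when an independent random vector is added to $X$.

### 1.2 A digression on small remainders

Suppose that $F=P+R$, where a generator $G$ fools $P$ and $\mathbb E|R(U)|^2$ is small. It does not follow that $G$ fools $F$. The support of $G$ is a tiny part of the space, and $R$ could be large on all of it.

The conclusion does follow if $G$ also fools $|R|^2$. Usually $|R|^2$ is no simpler than $F$. However, split the variables as $(u,x)$ and consider a weighted average $R(x)=\mathbb E_u[\psi(u)e^{\mathrm if(u,x)}]$. Then
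$$|R(x)|^2=\mathbb E_{u,u'}\Big[\psi(u)\overline{\psi(u')}\,e^{\mathrm i(f(u,x)-f(u',x))}\Big].$$
The terms of $f$ that involve only $x$ cancel, and every other term involves at most $d-1$ coordinates of $x$. So a generator for degree $d-1$ controls the size of $R$. We will write the Fourier remainder of a phase in terms of such averages.

### 1.3 Outline for the rest of the paper

Section 2 recalls the sparse JL constructions and their derandomization. Section 3 explains why the approach for linear forms does not extend directly. Section 4 proves Theorem 5, and Section 5 deduces Theorems 3 and 4.

## 2 Existing Derandomizations of JL

### 2.1 Construction of sparse and sign-consistent JL

Let $s\le m$ be powers of two, and divide the rows into $s$ equal blocks. For each block $r$ and column $i$, independently choose a uniform position $\pi_{r,i}\in[m/s]$ and a uniform sign $\sigma_{r,i}$. Put $\sigma_{r,i}/\sqrt s$ in that position and zeros in the rest of the block. For a unit vector $x$, the error is
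$$Z=\|Ax\|_2^2-1=\frac1s\sum_{r=1}^s\sum_{i\ne j}\mathbf 1[\pi_{r,i}=\pi_{r,j}]\,\sigma_{r,i}\sigma_{r,j}x_ix_j.$$
The sign-consistent version uses $\sigma_{1,i}$ in place of $\sigma_{r,i}$ for every $r$.

Regard each pair $(\pi_{r,i},\sigma_{r,i})$ as one symbol of $1+\log(m/s)$ bits. Then $Z$ has degree two in the first version and degree four in the second. We use the following known estimates.

**Lemma 6.** *Let $p\ge2$ be even.*

* *(a) ([KN14; CJN18]) In the first version, if $p\simeq s^2/m$, then $\|Z\|_p\lesssim\sqrt{p/m}+p/s$.*
* *(b) ([Jag19, Lemma 6]) In the sign-consistent version, if $m/s^2\ge e$, then $\|Z\|_p\lesssim p/(s\log(m/s^2))$.*

### 2.2 Discussion of bounded independence

Theorem 1 follows from Lemma 6 and Markov's inequality with $p\simeq\log(1/\delta)$. The $p$th moment is unchanged if the symbols are only $4p$-wise independent, which costs $O(p\log n)$ bits.

Theorem 2 saves randomness by multiplying several dense matrices of decreasing dimension. Such a product need not be sparse or sign-consistent. We instead keep the construction of Section 2.1 and generate its symbols pseudorandomly.

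## 3 Discussion of Fourier-Analytic Approaches

### 3.1 The approach of [GKM18] for linear forms

If $f$ has degree one, then $e^{\mathrm if}$ is a product of functions of single coordinates. The analysis in [GKM18] divides into cases according to the total variance of these factors. When it is large, the product has a small expectation. When it is small, the product is well approximated by a short expansion.

### 3.2 Failure of the product structure for quadratic forms

For a bilinear form in two separate sets of variables, two independent generators for degree one suffice, since fixing either set leaves a linear form. The sign-consistent error term is not of this kind, because every pair $\sigma_{1,i}\sigma_{1,j}$ can occur in it. Any division of the variables into a few groups leaves quadratic terms inside the groups. Lemma 8 below handles these terms through the cancellation of Section 1.2, with no division into cases.

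## 4 Proof of Theorem 5

The generator is obtained by iterating the following reduction.

**Lemma 7.** *For every $d\ge1$ there is a power of two $w_0$ with the following property. Let $\ell\ge2$ and $w>w_0$ be powers of two, and put $n=\ell2^w$ and $n'=\ell2^{w/2}$. From $O_d(\lceil\ell/w\rceil(w+\log\ell))$ bits one can explicitly sample a map*
$$\Pi:(\{0,1\}^{w/2})^{n'}\to(\{0,1\}^w)^n$$
*in which each output coordinate depends on a single input coordinate. Over the choice of both $\Pi$ and $U$, the vector $\Pi(U)$ $2^{-\ell-w}$-fools every phase of degree $d$.*

The main tool for Lemma 7 is an inequality that lowers the degree. Fix an integer $k\ge1$ and a function $h:[n]\to\mathbb Z$, and call $h(i)$ the *level* of $i$. Order the coordinates by increasing level, breaking ties by index. If $|\alpha|\ge k$, let $j$ be the $k$th nonzero coordinate of $\alpha$ in this order. The *head* $\alpha^h$ is the vector that agrees with $\alpha$ on $\{i:h(i)<h(j)\}$ and is zero elsewhere. Note that $|\alpha^h|<k$.

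**Lemma 8.** *Let $F$ be a phase of degree $d\ge1$ on $\Sigma^n$, and let $Q=\#\{\beta\in\Sigma^n:|\beta|\le k\}$. There is a finite list of functions $T$ with weights $\mu_T\ge0$, depending only on $F,k,h$, such that:*

1. *Each $T$ is the product of a phase of degree $d-1$ and a character $\chi_\beta$ with $|\beta|\le2k$. Moreover, $\sum_T\mu_T\le Q^2$.*
2. *If $X,v\in\Sigma^n$ are independent, and the restrictions of $v$ to the different levels are independent, then*

$$\operatorname{err}(F,X+v)^2\le(n+1)\Bigg(\underbrace{\sum_{|\alpha|\ge k}|\hat F(\alpha)|^2\big(\mathbb E\chi_{\alpha^h}(v)\big)^2}_{(*)}+\underbrace{\sum_T\mu_T\operatorname{err}(T,X)}_{(**)}\Bigg).$$

We prove Lemma 8 in Section 4.1. In Section 4.2 we construct $\Pi$ and estimate the biases in $(*)$. In Section 4.3 we bound $(**)$ by induction on the degree and obtain Lemma 7. Section 4.4 iterates it.

### 4.1 Proof of Lemma 8

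Relabel the coordinates so that the order is $1,\dots,n$. Let $\mathcal B_0=\{\beta:0<|\beta|<k\}$. For $j\in[n]$, let $\mathcal B_j$ consist of the $\beta$ with $|\beta|=k$ whose last nonzero coordinate is $j$. For $\beta\in\mathcal B_j$, put
$$F_\beta(x)=\mathbb E_u[\chi_\beta(u)F(u_{\le j},x_{>j})],$$
where $u$ is uniform on $\Sigma^n$.

The function $\chi_\beta F_\beta$ is the sum of $\hat F(\alpha)\chi_\alpha$ over those $\alpha$ that agree with $\beta$ on the first $j$ coordinates. All such $\alpha$ have $\alpha^h=\beta^h$, and each $\alpha$ with $|\alpha|\ge k$ arises from exactly one $\beta$. Hence
$$F-\hat F(0)=\sum_{\beta\in\mathcal B_0}\hat F(\beta)\chi_\beta+\sum_{j=1}^n\sum_{\beta\in\mathcal B_j}\chi_\beta F_\beta.\tag{2}$$

Fix a shift $\xi$. For $0\le j\le n$, let $\Delta_j$ be the expectation, at the point $\xi+X+v$, of the sum over $\mathcal B_j$ in (2). By Cauchy–Schwarz,
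$$|\mathbb EF(\xi+X+v)-\mathbb EF(U)|^2\le(n+1)\sum_{j=0}^n|\Delta_j|^2.\tag{3}$$

For $\beta\ne0$ we have $|\mathbb E\chi_\beta(\xi+X+v)|\le\operatorname{err}(\chi_\beta,X)\le1$. Cauchy–Schwarz and Parseval's identity therefore give
$$|\Delta_0|^2\le\sum_{\beta\in\mathcal B_0}\operatorname{err}(\chi_\beta,X).\tag{4}$$

Now let $j\ge1$. Write $v=v'+v''$, where $v'$ is supported on the levels below $h(j)$ and $v''$ on the remaining levels. The vectors $X,v',v''$ are independent. For $\beta\in\mathcal B_j$, the function $F_\beta$ does not depend on the coordinates that support $v'$, and $\chi_\beta(v')=\chi_{\beta^h}(v)$. Averaging over $v'$ first, we get
$$\Delta_j=\mathbb ER_j(\xi+v''+X),\qquad\text{where}\quad R_j=\sum_{\beta\in\mathcal B_j}\lambda_\beta\chi_\beta F_\beta,\quad\lambda_\beta=\mathbb E\chi_{\beta^h}(v).$$
Apply Jensen's inequality and then condition on $v''$. This gives
$$|\Delta_j|^2\le\mathbb E|R_j(U)|^2+\operatorname{err}(|R_j|^2,X).\tag{5}$$
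By Parseval's identity, $\sum_{j\ge1}\mathbb E|R_j(U)|^2$ equals $(*)$.

For the last term of (5), expand
$$|R_j|^2=\sum_{\beta,\beta'\in\mathcal B_j}\lambda_\beta\lambda_{\beta'}\,\mathbb E_{u,u'}\big[\chi_\beta(u)\chi_{\beta'}(u')\,T_{\beta,\beta',u,u'}\big],$$
where
$$T_{\beta,\beta',u,u'}(x)=\chi_{\beta+\beta'}(x)\,F(u_{\le j},x_{>j})\,\overline{F(u'_{\le j},x_{>j})}.$$

Write $F=\exp(\mathrm i\sum_{|I|\le d}f_I)$, with $f_I$ depending only on the coordinates in $I$. In the last two factors of $T_{\beta,\beta',u,u'}$, the terms with $I\subseteq\{j+1,\dots,n\}$ cancel. Every other term depends on at most $d-1$ coordinates of $x$. So $T_{\beta,\beta',u,u'}$ has the form required in part 1. Since $|\lambda_\beta|\le1$,
$$\operatorname{err}(|R_j|^2,X)\le\sum_{\beta,\beta'\in\mathcal B_j}\mathbb E_{u,u'}\operatorname{err}(T_{\beta,\beta',u,u'},X).\tag{6}$$

Let the list consist of the functions and weights on the right sides of (4) and (6). It depends only on $F,k,h$, and its total weight is $|\mathcal B_0|+\sum_{j\ge1}|\mathcal B_j|^2\le Q^2$. Substituting (4)–(6) into (3) and maximizing over $\xi$ proves the lemma. ∎

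### 4.2 Construction of $\Pi$ and bias of the heads

We use the notation of Lemma 7. Let $D$ be the smallest power of two with $D\ge10d$, and set
$$a=w/D,\qquad t=2^{-a},\qquad k_j=(100D)^{d-j+1}\lceil\ell/w\rceil\quad(1\le j\le d).$$
Choose $w_0$ so that $w>w_0$ implies $a\ge12$ and $2^a\ge\max\{3w,(100D)^d\}$. Then $a$ is an integer, each $k_j$ is even, and
$$\max\{32,\ell/w\}\le k_j\le\ell2^a.\tag{7}$$

For an integer $0\le u<2^{3w}$, obtain $\mathrm{rd}(u)$ by keeping the $2a+1$ binary digits of $u$ that start at its leading one and zeroing all later digits. Integers below $2^{2a+1}$ are unchanged. This rounding has three properties:

* It takes at most $3w\,2^{2a}\le2^{3a}$ values.
* Each value $\Lambda$ has at most $\max\{1,t^2\Lambda\}$ preimages.
* For each value $\Lambda$, we have $\mathrm{rd}(u)<\Lambda$ exactly when $u<\Lambda$.

Sample the following $d+3$ families, indexed by $i\in[n]$:
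$$z_i\in\Sigma,\qquad c_i\in\Sigma,\qquad g(i)\in[\ell2^{2a}],\qquad u_j(i)\in\{0,\dots,2^{3w}-1\}\quad(1\le j\le d).$$
Each family is uniform and $2k_1$-wise independent, and the families are independent of each other. This costs $O_d(\lceil\ell/w\rceil(w+\log\ell))$ bits.

Put $h_j(i)=\mathrm{rd}(u_j(i))$ and $H(i)=(g(i),h_1(i),\dots,h_d(i))$. There are at most $\ell2^{2a+3ad}\le n'$ possible values of $H(i)$, which we identify with elements of $[n']$. Fix an $\mathbb F_2$-subspace $\Gamma\subseteq\Sigma$ of dimension $a$, and read the first $a$ bits of each input symbol as an element of $\Gamma$. Define
$$\Pi(y)_i=z_i+c_i\,y_{H(i)}.$$

For the rest of this subsection, fix $j$ and write $h=h_j$ and $k=k_j$. We first show that heads are rarely short. We use the following inequality of Bellare and Rompel [BR94, Lemma 2.3]. If $k\ge4$ is even and $N$ is a sum of $k$-wise independent $[0,1]$-valued variables with $\mathbb EN=\nu$, then
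$$\mathbb P[|N-\nu|\ge b]\le8\big((k\nu+k^2)/b^2\big)^{k/2}\qquad(b>0).\tag{8}$$

**Proposition 9.** *If $|\alpha|\ge k$, then $\mathbb P_h[|\alpha^h|<k/2]\le2^{3a+3}(8t)^{k/2}$.*

*Proof.* Let $N_\Lambda$ and $N_{<\Lambda}$ count the nonzero coordinates of $\alpha$ at level $\Lambda$ and below level $\Lambda$. If $|\alpha^h|<k/2$, then the level $\Lambda$ of the $k$th nonzero coordinate satisfies
$$N_{<\Lambda}<k/2\quad\text{and}\quad N_\Lambda>k/2.$$
There are at most $2^{3a}$ levels. So it suffices to bound the probability of this event by $8(8t)^{k/2}$ for each fixed $\Lambda$.

Put $\nu=\mathbb EN_{<\Lambda}=|\alpha|\Lambda2^{-3w}$. By (7), we have $n2^{-3w}\le kw2^{-2w}\le tk$. The bound on preimages then gives $\mathbb EN_\Lambda\le\max\{tk,t^2\nu\}$.

If $\nu\le k/t$, then $\mathbb EN_\Lambda\le tk$. A union bound over sets of $k/2$ coordinates gives
$$\mathbb P[N_\Lambda\ge k/2]\le\frac{(tk)^{k/2}}{(k/2)!}\le(2et)^{k/2}.$$
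If $\nu>k/t$, then (8) with $b=\nu/2$ gives
$$\mathbb P[N_{<\Lambda}<k/2]\le8(8k/\nu)^{k/2}\le8(8t)^{k/2}.\qquad∎$$

Next, let $y^j$ be an array of independent uniform elements of $\Gamma$, indexed by the possible pairs $(g(i),h_j(i))$. Define $v^j\in\Sigma^n$ by
$$v^j_i=c_i\,y^j_{g(i),h_j(i)}.$$
For fixed $g,c,h_j$, the restrictions of $v^j$ to the different levels of $h_j$ are independent.

**Proposition 10.** *If $|\alpha|\ge k$, then $\mathbb E_{g,c,h}\big(\mathbb E_{y^j}\chi_{\alpha^h}(v^j)\big)^2\le2^{-ak/4}$.*

*Proof.* Fix $h$, and let $S$ be the support of $\alpha^h$, so that $|S|<k$. Given $g$, partition $S$ into cells according to the value of $(g(i),h(i))$.

The inner expectation is $1$ if $\sum_{i\in C}\alpha_ic_i$ is orthogonal to $\Gamma$ under the trace form for every cell $C$, and it is $0$ otherwise. Over the choice of $c$, these sums are independent and uniform on $\Sigma$. Each is orthogonal to $\Gamma$ with probability $t$. So the average over $c$ is at most $t^{|g(S)|}$.

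Now reveal the values $g(i)$, $i\in S$, one at a time. By (7), each repeats an earlier value with conditional probability at most $k/(\ell2^{2a})\le t$. Otherwise it contributes a factor $t$. Hence $\mathbb E_g\,t^{|g(S)|}\le(2t)^{|S|}$.

By Proposition 9, the quantity in the statement is at most
$$2^{3a+3}(8t)^{k/2}+(2t)^{k/2}\le2^{3a+4+3k/2-ak/2}\le2^{-ak/4}.$$
The last step uses $ak/8\ge3a+4$ and $ak/8\ge3k/2$, which hold because $k\ge32$ and $a\ge12$. ∎

### 4.3 Bounding $(*)$ and $(**)$ to prove Lemma 7

Let the arrays $y^1,\dots,y^d$ be independent. Put $X_0=z$ and $X_j=X_{j-1}+v^j$. Write $\omega=(g,c,h_1,\dots,h_d)$. In this subsection, $\operatorname{err}$ is computed with $\omega$ fixed, so the randomness comes from $z$ and the arrays. Set $\gamma_0=0$ and
$$\gamma_j=\sup\{\mathbb E_\omega\operatorname{err}(F,X_j):F\text{ a phase of degree }j\}\qquad(1\le j\le d).$$
We prove by induction that
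$$\gamma_j\le2^{-ak_j/16}.\tag{9}$$

Fix a phase $F$ of degree $j$. For each $\omega$, apply Lemma 8 with $k=k_j$, $h=h_j$, $X=X_{j-1}$ and $v=v^j$. Proposition 10 and Parseval's identity give
$$\mathbb E_\omega(*)\le2^{-ak_j/4}.$$

We turn to $(**)$. If $j=1$, each $T$ is a constant multiple of a character on at most $2k_1$ coordinates. Since $z$ is $2k_1$-wise independent, $(**)=0$.

If $j\ge2$, each $T$ is a phase of degree $j-1$. The list of functions $T$ and their weights depend on $\omega$ only through $h_j$. The law of $X_{j-1}$ depends on $\omega$ only through $(g,c,h_1,\dots,h_{j-1})$, which is independent of $h_j$. Conditioning on $h_j$ therefore gives $\mathbb E_\omega(**)\le Q^2\gamma_{j-1}$. By (7),
$$Q\le(en/k_j)^{k_j}2^{wk_j}\le(ew2^w)^{k_j}2^{wk_j}\le2^{3wk_j}.$$
Since $w=Da$ and $k_{j-1}=100Dk_j$, the induction hypothesis yields
$$\mathbb E_\omega(**)\le2^{6Dak_j-100Dak_j/16}\le2^{-ak_j/4}.$$

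In both cases, Jensen's inequality gives $\gamma_j^2\le2(n+1)2^{-ak_j/4}$. Also,
$$ak_j/16\ge6w\lceil\ell/w\rceil\ge\ell+w,$$
so $2(n+1)\le2^{2(\ell+w)}\le2^{ak_j/8}$. This proves (9), and in particular $\gamma_d\le2^{-\ell-w}$.

It remains to compare $X_d$ with $\Pi(U)$. For fixed $\omega$, we have $\Pi(U)=z+v$, where $v$ is independent of $z$ and uniform on the $\mathbb F_2$-subspace
$$V=\{(c_iy_{H(i)})_{i\in[n]}:y\in\Gamma^{n'}\}.$$
Every $v^j$ lies in $V$, because $H(i)$ determines $(g(i),h_j(i))$. Taking $v$ independent of the arrays, we see that $z+v$ and $X_d+v$ have the same law. Hence $\operatorname{err}(F,\Pi(U))\le\operatorname{err}(F,X_d)$ for every $F$. Averaging over $\omega$ proves Lemma 7. ∎

### 4.4 Completing the proof of Theorem 5

Let $\ell$ be the smallest power of two with $\ell\ge\log(1/\delta)$. Let $W$ be the smallest power of two with $W\ge\max\{w,\log n,w_0\}$. By ignoring extra coordinates and extra bits, it suffices to generate $\ell2^W$ symbols of $W$ bits.

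For each power of two $b$ with $w_0\le b\le W$, we define a generator $G_b$ that outputs $\ell2^b$ symbols of $b$ bits. Let $G_{w_0}$ be uniform, at a cost of $O_d(\ell)$ bits. For $b>w_0$, put $G_b=\Pi_b(G_{b/2})$, where $\Pi_b$ is an independently sampled map from Lemma 7.

If $F$ is a phase of degree $d$, then so is $F\circ\Pi_b$ for every fixed $\Pi_b$, because each output coordinate depends on one input coordinate. Thus the error of $G_b$ exceeds that of $G_{b/2}$ by at most $2^{-\ell-b}$. The error of $G_W$ is at most $\sum_b2^{-\ell-b}\le\delta$.

Sampling $\Pi_b$ costs $O_d(b+\ell+(\ell\log\ell)/b)$ bits. Summing over powers of two gives
$$O_d(W+\ell\log W+\ell\log\ell)=O_d(W+\ell\log\ell),$$
where we used $\ell\log(W/\ell)\le W$. This is $O_d(w+L(n,\delta))$.

Computing one output coordinate requires one coordinate from each stage, so the generator is explicit. ∎

## 5 Proofs of Theorems 3 and 4

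We pass from characteristic functions to probabilities by a standard smoothing argument.

**Lemma 11.** *Suppose that real random variables $Y,Y'$ satisfy $|\mathbb Ee^{\mathrm i\theta Y}-\mathbb Ee^{\mathrm i\theta Y'}|\le\gamma$ for all real $\theta$. For every closed interval $I$ of length $0<|I|<\infty$ and every $\eta>0$,*
$$\mathbb P[\operatorname{dist}(Y,I)<\eta]\ge\mathbb P[Y'\in I]-(1+|I|/\eta)\gamma.$$

*Proof.* By translation, assume $I=[-r,r]$. The triangle function $\psi_b(y)=\max\{0,1-|y|/b\}$ is the characteristic function of the Fejér distribution, so $|\mathbb E\psi_b(Y)-\mathbb E\psi_b(Y')|\le\gamma$. The function
$$\frac{r+\eta}{\eta}\,\psi_{r+\eta}-\frac r\eta\,\psi_r$$
takes values in $[0,1]$, equals one on $I$, and vanishes at distance at least $\eta$ from $I$. Compare its expectations at $Y$ and $Y'$. ∎

### 5.1 Proof of Theorem 3

Let $p$ be the smallest even integer with $p\ge\log(4/\delta)$. For part (a), take powers of two $s\simeq p/\epsilon$ and $m\simeq p/\epsilon^2$ with $s\le m$. For part (b), take powers of two with $s\simeq p/(\epsilon\log B)$ and $Bs^2\le m<2Bs^2$. With suitable constants, Lemma 6 gives $\|Z\|_p\le\epsilon/4$ for independent symbols. Hence $\mathbb P[|Z(U)|>\epsilon/2]\le\delta/4$.

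If $m\ge n$, use the identity matrix instead. Otherwise, generate the $ns$ symbols by Theorem 5 with degree four and error $\delta/6$. The seed length is $O(L(n,\delta))$. Every outcome has the required sparsity and, in part (b), is sign-consistent.

Each $e^{\mathrm i\theta Z}$ is a phase of degree four. Lemma 11 with $I=[-\epsilon/2,\epsilon/2]$ and $\eta=\epsilon/2$ gives
$$\mathbb P[|Z(G)|\ge\epsilon]\le\delta/4+3\cdot\delta/6<\delta,$$
which implies (1). ∎

### 5.2 Thresholds over arbitrary alphabets

The next argument is the one used for halfspaces in [GKM18].

**Proposition 12.** *Put $M=w+\log(n/\delta)$. There is an explicit generator with seed length $O_d(M\log M)$ that $\delta$-fools $\mathbf 1[f\ge\theta]$ for every $f:\Sigma^n\to\mathbb R$ of degree $d$ and every $\theta$.*

*Proof.* The condition $f(x)\ge\theta$ is a linear inequality in the indicators $\mathbf 1[x_I=b]$ with $|I|\le d$ and $b\in\Sigma^I$. There are $N\le(n2^w+1)^d$ of these. Every halfspace on $\{0,1\}^N$ can be written with integer weights and threshold of size $2^{O(N\log N)}$ [MTT61]. So the condition is equivalent to $f'(x)\ge0$, where $f'$ has degree $d$ and takes integer values in $[-R,R]$ for an integer $R=2^{O(N\log N)}$.

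On $\mathbb Z_{2R+1}$, the indicator of $\{0,\dots,R\}$ has Fourier coefficient at most $1/(2|q|)$ in modulus at each frequency $q$ with $0<|q|\le R$. Therefore $\mathbf 1[f\ge\theta]$ is a linear combination of the phases $e^{2\pi\mathrm iqf'/(2R+1)}$, with coefficients of total modulus $O(N\log N)$. Apply Theorem 5 with error $\delta/O(N\log N)$. ∎

This also covers polynomials of arbitrary independent real variables. Replace a variable with quantile function $q$ by $q((b+\frac12)2^{-w})$, where $b$ is uniform on $\{0,\dots,2^w-1\}$. The probability of any interval changes by at most $2^{1-w}$. With the other variables fixed, $\{f\ge\theta\}$ is a union of at most $d+1$ intervals. Replacing all $n$ variables thus changes $\mathbb P[f\ge\theta]$ by at most $(d+1)n2^{1-w}$. Taking $w=O_d(\log(n/\delta))$ in Proposition 12 gives seed length $O_d(\log(n/\delta)\log\log(n/\delta))$.

### 5.3 Proof of Theorem 4

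To obtain the optimal dependence on $n$, we first reduce to $\mathrm{poly}(1/\delta)$ variables. We use a form of the regularity lemma of [DSTW14], proved in Appendix A. For a leaf $\rho$ of a decision tree, $f_\rho$ denotes the restriction of $f$ to that leaf.

**Lemma 13.** *There is a universal $c>0$ such that the following holds with $\tau=(c\delta/d)^{16d}$. Every polynomial $f$ of degree $d$ on $\{\pm1\}^n$ has a decision tree of depth at most $\Delta=O_d(\tau^{-1}\log(1/\delta))$ in which a uniform input reaches a good leaf with probability at least $1-\delta$. Here $\rho$ is good if $f_\rho=0$ or*
$$\mathbb P\big[\tau\le|f_\rho(U)|/\|f_\rho\|_2\le1/\tau\big]\ge1-\delta.$$

*Proof of Theorem 4.* By changing the constant term, assume $\theta=0$. Let $K$ be the smallest power of two with $K\ge\Delta^2/\delta$. Independently choose

* a uniform, pairwise independent map $g:[n]\to[K]$;
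* a vector $X\in\{\pm1\}^n$ from Theorem 5 that $\delta\tau^2$-fools phases of degree $2d$;
* a uniform vector $y\in\{\pm1\}^K$.

Put $x_i=X_iy_{g(i)}$.

Consider a good leaf $\rho$, which fixes the coordinates in a set $J$. With probability at least $1-\delta$, the map $g$ is injective on $J$. Fix such a $g$. The vector $x$ reaches $\rho$ exactly when $y_{g(j)}=\rho_jX_j$ for all $j\in J$. This event has probability $2^{-|J|}$ for every value of $X$. So conditioning on it leaves the joint law of $X$ and the other entries of $y$ unchanged.

Under this conditioning, a coordinate $i\notin J$ satisfies $x_i=\rho_jX_iX_j$ if $g(i)=g(j)$ for some $j\in J$, and $x_i=X_iy_{g(i)}$ otherwise. Once the other entries of $y$ are fixed, $f(x)$ has degree $2d$ in $X$. If $X$ were uniform, then $(x_i)_{i\notin J}$ would be uniform. Hence the conditional characteristic function of $f(x)$ is within $\delta\tau^2$ of that of $f_\rho(U)$.

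If $f_\rho\ne0$, apply Lemma 11 with $I=\|f_\rho\|_2\cdot[\tau,1/\tau]$ and $\eta=\tau\|f_\rho\|_2$. Since $1+|I|/\eta=\tau^{-2}$, we get
$$\mathbb P[f(x)\ge0\mid g,\ x\text{ reaches }\rho]\ge\mathbb P[f_\rho(U)\ge0]-2\delta.$$
This inequality is trivial if $f_\rho=0$. Averaging over $g$ and summing over the good leaves gives
$$\mathbb P[f(x)\ge0]\ge\mathbb P[f(U)\ge0]-4\delta.$$
The same argument with $-I$ gives the corresponding bound for the event $f<0$. So $x$ $4\delta$-fools $\mathbf 1[f\ge0]$.

Finally, for fixed $X$ and $g$, the function $f(x)$ has degree $d$ in $y$. Generating $y$ by Proposition 12 therefore adds at most $\delta$ to the error. Since $\log K$ and $\log(1/\tau)$ are $O_d(\log(1/\delta))$, the seeds for $g$, $X$ and $y$ have total length $O_d(L(n,\delta))$. None of them depends on $f$. Replacing $\delta$ by $\delta/5$ completes the proof. ∎

## A Proof of Lemma 13

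For a multilinear polynomial $P=\sum_S\hat P(S)\prod_{i\in S}x_i$ of degree $d$, put $\mathrm{Inf}_i(P)=\sum_{S\ni i}\hat P(S)^2$. We use three standard facts, in which $\mathcal N$ is a standard gaussian vector.

* **Bonami's inequality.** $\|P(U)\|_4^2\le3^d\|P(U)\|_2^2$.
* **Invariance** [MOO10, Theorem 2.1]. If $P$ is nonconstant and $\mathrm{Inf}_i(P)\le\kappa\operatorname{Var}P$ for all $i$, then the distribution functions of $P(U)$ and $P(\mathcal N)$ differ by $O(d\kappa^{1/(8d)})$.
* **Anticoncentration** [CW01]. If $P\ne0$, then $\mathbb P[|P(\mathcal N)|\le\eta\|P\|_2]=O(d\eta^{1/d})$.

Call $P$ *regular* if $\mathrm{Inf}_i(P)\le\tau\|P\|_2^2$ for every $i$. The tree queries a coordinate that violates this condition for the current restriction, and it stops when there is none.

We first bound the depth. The potential $\Phi(P)=\sum_S2^{|S|}\hat P(S)^2$ lies between $\|P\|_2^2$ and $2^d\|P\|_2^2$. Querying a violating coordinate $i$ lowers its expectation by
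$$\sum_{S\ni i}2^{|S|-1}\hat P(S)^2\ge\mathrm{Inf}_i(P)\ge\tau2^{-d}\Phi(P).$$
Start from an irregular $P$, and let $E$ be the event that the process has not stopped after $q=\lceil(d+1)2^d/\tau\rceil$ queries. Then
$$\mathbb E[P(U)^2\mathbf 1_E]\le(1-\tau2^{-d})^q\,2^d\|P\|_2^2\le\tfrac12\|P\|_2^2.$$
By Cauchy–Schwarz and Bonami's inequality,
$$\tfrac12\|P\|_2^2\le\mathbb E[P(U)^2\mathbf 1_{E^c}]\le3^d\|P\|_2^2\,\mathbb P[E^c]^{1/2}.$$
So each round of $q$ queries stops the process with conditional probability at least $9^{-d}/4$. Truncate the tree after $O(9^d\log(1/\delta))$ rounds. A uniform input then reaches a regular leaf with probability at least $1-\delta$.

It remains to show that regular leaves are good. Let $P$ be regular and nonzero, normalized so that $\|P\|_2=1$. Markov's inequality gives $\mathbb P[|P(U)|>1/\tau]\le\tau^2$.

If $\operatorname{Var}P\le\sqrt\tau$, then $|\mathbb EP|\ge3/4$, and Chebyshev's inequality gives $\mathbb P[|P(U)|<\tau]\le4\sqrt\tau$. Otherwise, every influence is at most $\sqrt\tau\operatorname{Var}P$. Invariance and anticoncentration then give $\mathbb P[|P(U)|<\tau]=O(d\tau^{1/(16d)})$. In either case the total failure probability is at most $\delta$ when $c$ is small enough. ∎
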